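\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\newcommand \QQ {{\mathbb Q}}
\newcommand \FF {{\mathbb F}}
\newcommand \AAA {{\mathbb A}}
\newcommand \ZZ {{\mathbb Z}}
\newcommand \LL {{\mathbb L}}
\newcommand \cP {{\mathcal P}}
\newcommand \cC {{\mathcal C}}
\newcommand \one {{\mathbf 1}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\emph{Step #1.}}}

\begin{document}
\begin{center}
    \LARGE
    {\bf On the universality of graph hypersurfaces\\
    of planar primitive $\phi^4$ graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\medskip
\begin{abstract}
\noindent We prove that the number of $\FF_q$-points of any scheme of finite type over $\ZZ$ is, for $q\geq3$, a linear combination over $\QQ(q)$ of the point counts of graph hypersurfaces of planar primitively log divergent graphs in $\phi^4$ theory. These hypersurfaces also span the Grothendieck ring of $\QQ$-varieties over $\QQ(\LL)$. Up to Tate twist, every irreducible Galois representation coming from a smooth projective variety occurs in this way at every sufficiently large loop number.
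\end{abstract}

\section*{Introduction}

To a graph $\Gamma$ with edge set $E(\Gamma)$, loops and multiple edges allowed, one attaches the polynomial
\[
 \Psi_\Gamma=\sum_{T}\prod_{e\notin T}x_e,
\]
in which $T$ runs through the spanning trees. Its zero locus $X_\Gamma\subset\AAA^{|E(\Gamma)|}_\ZZ$ is the graph hypersurface, and we put $F_\Gamma(q)=\#X_\Gamma(\FF_q)$. The graphs that matter most in physics are special. A connected graph is \emph{primitive} (primitively log divergent) if $|E(\Gamma)|=2h_1(\Gamma)$, while $|E(\Gamma')|>2h_1(\Gamma')$ for each proper subgraph $\Gamma'$ with at least one edge. It belongs to \emph{$\phi^4$ theory} if all its degrees are at most 4.

Kontsevich conjectured that $F_\Gamma$ is always a polynomial. Belkale and Brosnan \cite{BB} showed that, on the contrary, these functions span the counting functions of all schemes, once suitable polynomials in $q$ are inverted. Their construction rests on graphs with a vertex joined to all the others, and so it leaves open what happens for physical graphs.

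For physical graphs the known results concern particular geometries. Doryn \cite{D} and Schnetz \cite{Sch} found primitive $\phi^4$ graphs with 14 edges whose count is not a polynomial. Brown and Schnetz \cite{BS} found graphs, one of them planar, whose count involves a singular K3 surface. Further examples come from the invariant $c_2=F_\Gamma(q)/q^2\bmod q$, see \cite{BS2}, \cite{Lo}, \cite{Sch2}. Their list is sparse, and this led to the suggestion in \cite{BS2} that the counting functions of $\phi^4$ graphs are much more constrained than those of arbitrary graphs.

We show that no such constraint exists on their linear span. \emph{Universality holds for graphs that are at the same time planar, primitive and in $\phi^4$ theory.} One may even ask that the four external legs lie in one face. In particular, each elliptic curve over $\QQ$ contributes to the cohomology of a planar primitive $\phi^4$ graph hypersurface.

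The proof writes the count of an arbitrary graph in terms of the counts of such graphs, and then applies \cite{BB}. Section 1 recovers $F_\Gamma$ from flows with values in the null cone of a quadratic space. Sections 2, 3 and 4 remove crossings, unwanted degrees and subdivergences, in this order. Section 5 collects the results.

Several ingredients have precedents. Configurations of vectors in a space with a bilinear form are central to \cite{BB}. Replacing a piece of a graph by a linear combination of pieces is the interpolation method of counting complexity \cite{V}, and spaces of planar homomorphism counts are studied in \cite{MR}. Recurrences for wheels and zigzags, related to Lemma \ref{zig}, appear in \cite{D} and \cite{BS}.

Some denominators are unavoidable in the Grothendieck ring \cite{AM}. Ours are more general than those of \cite{BB}, and may vanish at $q=2$; we do not know whether the denominators of \cite{BB} suffice. Since $q$ is inverted, we make no claim about $c_2$ or about Feynman periods.

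\section{Null flows}

A \emph{four-point graph} is a connected plane graph with four vertices of degree 3 and all other vertices of degree 4. Let $\cP$ be the class of primitive four-point graphs whose trivalent vertices lie on a common face. Let $R\subset\QQ(q)$ be the ring of rational functions with no pole at any integer $q\geq3$. Our main result is the following.

\begin{theorem}\label{main}
For every scheme $Y$ of finite type over $\ZZ$ there are finitely many $\Gamma_i\in\cP$ and $r_i\in R$ such that
\[
 \#Y(\FF_q)=\sum_i r_i(q)F_{\Gamma_i}(q)\qquad\text{for all prime powers }q\geq3.
\]
\end{theorem}

It is convenient to work with $U(\Gamma)=1-q^{-|E(\Gamma)|}F_\Gamma(q)$, which vanishes for disconnected graphs. The result we quote is this.

\begin{theorem}[Belkale--Brosnan \cite{BB}]\label{bb}
After the polynomials $q^j-q$, $j\geq2$, are inverted, the counting function of any scheme of finite type over $\ZZ$ is a $\ZZ[q]$-linear combination of functions $U(\Gamma)$. The same holds for classes in the Grothendieck ring, with $\LL=[\AAA^1]$ in place of $q$.
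\end{theorem}

From now on $q\geq3$ and $n=q-1$. Let $W=\FF_q^k\oplus\FF_q^k$, with quadratic form $Q(x,y)=\sum x_iy_i$ and polar form $B(v,w)=Q(v+w)-Q(v)-Q(w)$. A vector is \emph{null} if $Q$ vanishes on it. Put
\[
 t=q^k,\qquad [v]=\one_{Q(v)=0},\qquad A(v)=q[v],\qquad \Delta(v)=t\,\one_{v=0},
\]
and fix a nontrivial additive character $\chi$ of $\FF_q$. A \emph{null flow} on $\Gamma$ is an element of $H_1(\Gamma,W)$ whose value on each edge is null. Define
\[
 Z(\Gamma)=t^{|V(\Gamma)|-|E(\Gamma)|-1}\,\#\{\text{null flows on }\Gamma\}.
\]
This does not change if we subdivide an edge or remove a pendant edge.

\begin{lemma}\label{flow}
For fixed $q$, $Z(\Gamma)$ is a polynomial in $t$ with constant term $U(\Gamma)$.
\end{lemma}
\begin{proof}
Let $G(x)$ be the matrix of the bilinear form $\sum x_ep_ep'_e$ on $H_1(\Gamma,\FF_q)$ in an integral cycle basis. For connected $\Gamma$ its determinant is $\Psi_\Gamma(x)$. The number of null flows is
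\[
 q^{-|E(\Gamma)|}\sum_x\sum_{p\in H_1(\Gamma,W)}\chi\Big(\sum_e x_eQ(p_e)\Big)
 =q^{-|E(\Gamma)|}\sum_x t^{h_1(\Gamma)+\operatorname{corank}G(x)}.
\]
If $\Gamma$ has $c$ components, then $Z(\Gamma)=t^{c-1}q^{-|E(\Gamma)|}\sum_xt^{\operatorname{corank}G(x)}$.
\end{proof}

Our coefficients will lie in the ring
\[
 \Lambda=\{f/g:\ f,g\in R[t],\ g|_{t=0}\in R^\times\}.
\]
An identity with such coefficients is meant to hold for each $q\geq3$ and all sufficiently large $k$. By Lemma \ref{flow}, a $\Lambda$-linear relation between the $Z(\Gamma)$ is, for fixed $q$, an identity of rational functions of $t$. At $t=0$ it gives an $R$-linear relation between the $U(\Gamma)$.

A \emph{diagram} is a graph embedded in a disc, with vertices $a_1,\dots,a_d$ on the boundary in this cyclic order and all other vertices inside. We regard the vertices as variables in $W$. If there are $s$ inner vertices, the \emph{amplitude} of the diagram is the function
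\[
 (a_1,\dots,a_d)\longmapsto t^{-s}\sum_{\text{inner vertices}}\ \prod_{\text{edges }mm'}[m-m'].
\]
A \emph{planar function} is a $\Lambda$-linear combination of amplitudes. Planar functions can be glued. That is, if we place them on non-overlapping polygons in a disc, multiply them, and apply $t^{-1}\sum_m$ for each inner vertex $m$, then the result is planar.

Let $\Gamma$ be a connected plane graph. Its null flows correspond to labellings of the faces by points of $W$, up to translation, such that adjacent labels differ by a null vector. Given a vertex and a translation invariant function $\Phi$ of the labels at its corners, define $Z(\Gamma;\Phi)$ like $Z(\Gamma)$, counting each flow with weight $\Phi$. This may be done at several vertices at once. The definitions give two rules.
\begin{itemize}
\item[(I)] Let $\Phi$ be an amplitude. Draw its diagram in the corresponding face of the dual graph of $\Gamma$. If the result is connected, then $Z(\Gamma;\Phi)=Z(\Gamma')$, where $\Gamma'$ is the dual of the result. Each additional component contributes $t$ times the $Z$ of its own dual, so in the disconnected case the value at $t=0$ is zero.
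\item[(II)] Let $\Phi=\Delta(a_i-a_j)$. Then $Z(\Gamma;\Phi)=Z(\Gamma')$, where $\Gamma'$ arises by cutting the vertex in two along a line from the corner $a_i$ to the corner $a_j$.
\end{itemize}

We now find some planar functions. Put
\[
 \hat f(p)=t^{-1}\sum_vf(v)\chi(B(p,v)),\qquad (f*g)(v)=t^{-1}\sum_zf(z)g(v-z).
\]
Then $\widehat{f*g}=\hat f\hat g$, $\hat\Delta=1$ and $\hat1=\Delta$. We have $\sum_v\chi(\lambda Q(v))=t$ for $\lambda\neq0$, so completing the square gives $\hat A=\Delta+A-1$. Thus $\hat A(0)=t+n$, and $\hat A$ is $n$ or $-1$ elsewhere. It follows that
\begin{equation}\label{AA}
 A*A=(q-2)A+n\Delta+t+q.
\end{equation}
In particular the function $\Delta(a-b)$ of two variables is planar.

For $p_1,p_2,p_3\in W$ and $r_1,r_2,r_3\in\FF_q$ we have
\begin{multline}\label{three}
 q^3t^{-1}\#\{m:\ Q(m-p_i)=r_i,\ i=1,2,3\}\\
 =q\nu-q^2+\sum_{\lambda_1+\lambda_2+\lambda_3=0}\Delta\Big(\sum\lambda_ip_i\Big)\chi\Big(\sum\lambda_i(Q(p_i)-r_i)\Big),
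\end{multline}
where $\nu$ counts the solutions $\mu\in\FF_q^3$ of
\[
 \sum\mu_i=1,\qquad \sum_{i<j}\mu_i\mu_jQ(p_i-p_j)=\sum\mu_ir_i.
\]
To see this, sum $t^{-1}\chi(\sum\lambda_i(Q(m-p_i)-r_i))$ over all $m$ and $\lambda$. If $\sum\lambda_i=0$, the argument is affine in $m$, and we get the last term. Otherwise write $\lambda=s\mu$ with $s\ne0$ and $\sum\mu_i=1$, and use
\[
 \sum\mu_iQ(m-p_i)=Q\Big(m-\sum\mu_ip_i\Big)+\sum_{i<j}\mu_i\mu_jQ(p_i-p_j).
\]

On the triples $(a,b,c)$ with $a-b$ null, define
\begin{gather*}
 N=t^{-1}\sum_m[m-a][m-b][m-c],\qquad T=[c-a][c-b],\\
 H=\one_{Q(c-a)=Q(c-b)},\qquad L=\sum_{\mu\in\FF_q}\Delta(c-\mu a-(1-\mu)b),
\end{gather*}
and extend these functions by zero.

\begin{lemma}\label{star}
The functions $H$ and $L$ are planar. For $a-b$ null,
\begin{align}
 q^3N&=t+qn+qH+q^2(q-2)T+n\Delta(a-b)+nL,\label{N}\\
 nL&=q^3NT-(t+q^2n)T-n\Delta(a-b)T.\label{L}
\end{align}
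\end{lemma}
\begin{proof}
Apply (\ref{three}) with $r_i=0$. The equation for $\nu$ is
\[
 (1-\mu_a-\mu_b)\big(\mu_aQ(c-a)+\mu_bQ(c-b)\big)=0.
\]
It defines two crossing lines, two parallel lines or the whole plane, so $\nu=2q-1+H+q(q-2)T$. In the last sum of (\ref{three}), the terms with $\lambda_c=0$ give $t+n\Delta(a-b)$. In the other nonzero terms $c$ lies on a null line with $a$ and $b$. The character is then 1, and these terms give $nL$. This proves (\ref{N}), and multiplication by $T$ gives (\ref{L}). Now $L$ is planar by (\ref{L}), and $H$ is planar by (\ref{N}).
\end{proof}

\section{Crossings}

\begin{proposition}\label{planar}
The function $\Delta(a-b+c-d)$ of $(a,b,c,d)$ is planar. Consequently every $U(\Gamma)$ is an $R$-linear combination of the $U(\Gamma')$ of connected plane graphs $\Gamma'$.
\end{proposition}
\begin{proof}
We first deduce the second statement from the first. Draw a connected graph $\Gamma$ in the plane with transversal crossings, and let $\tilde\Gamma$ be the plane graph in which the crossings are vertices. A flow on $\tilde\Gamma$ comes from $\Gamma$ exactly when the corners of each crossing satisfy $a-b+c-d=0$. Each crossing lowers $|V|-|E|$ by one. Hence $Z(\Gamma)$ equals $Z(\tilde\Gamma)$ with the weight $\Delta(a-b+c-d)$ at every crossing, and rule (I) applies.

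For the first statement write $v=d-a$, $w=b-a$ and $h(v,w)=\one_{B(v,w)\neq0}$.

\step{1} We show that
\[
 K=\Delta(a-b+c-d)\,[v][w]\,h(v,w)
\]
is planar. In this step all functions of $(a,b,c,d)$ include the factor $[a-b][b-c][c-d][d-a]$. The function
\[
 q^2t^{-1}\sum_mH(a,b,m)H(c,d,m)
\]
is planar by Lemma \ref{star}. Expressing the two conditions by characters and summing over $m$, we rewrite it as
\[
 \sum_{x,y\in\FF_q}\Delta\big(x(a-b)+y(c-d)\big)\,\chi\big(x(Q(a)-Q(b))+y(Q(c)-Q(d))\big).
\]
The terms with $xy=0$ give $t+n\Delta(a-b)+n\Delta(c-d)$. So the sum $\Theta$ of the other terms is planar. In these put $x=sy$, and translate so that $a=0$. On the support of such a term $c=v+sw$, and the character is $\chi(ysB(v,w))$. Moreover $0=Q(c-b)=(s-1)B(v,w)$, so $B(v,w)\neq0$ forces $s=1$. Summing over $y\ne0$, we get
\[
 \Theta=nK_0-K,\qquad K_0=\one_{B(v,w)=0}\sum_{s\neq0}\Delta(c-d-sw).
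\]

To separate the two terms, consider the operator
\[
 (\sigma\Phi)(a,b,c,d)=[a-b][b-c]\sum_{\lambda\neq0}\Phi(a,a+\lambda w,c,d).
\]
It preserves planarity, since it glues to $\Phi(a,b',c,d)$ the edge $bc$ and the function $L(a,b,b')-[a-b]\Delta(b'-a)$. We have $\sigma K_0=nK_0$. In $\sigma K$ we have $c=d+\lambda w$ and $B(v,w)\ne0$, so the factor $[b-c]$ forces $\lambda=1$. Thus $\sigma K=K$, and
\[
 (q-2)K=\sigma\Theta-n\Theta
\]
is planar.

\step{2} Let $\cC$ be the $\Lambda$-module of functions $f(v,w)$ for which $\Delta(a-b+c-d)f(v,w)$ is planar. We know that $[v][w]h\in\cC$, and we want $1\in\cC$.

The module $\cC$ is stable under multiplication by $[v]$ and by $[w]$ (add an edge), and under the exchange of $v$ and $w$ (reflect the disc). It is also stable under convolution in $v$: glue two parallelograms along a side $w$ and sum over the two ends of this side. Take all Fourier transforms in $v$. It follows that if $f\in\cC$, and $\pi\in\Lambda[\xi]$ has no constant term, then $\pi(\hat f)$ is the transform of an element of $\cC$.

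Put $g=A(v)h$. From $h=1-q^{-1}\sum_\mu\chi(\mu B(v,w))$ we get
\begin{equation}\label{gh}
 \hat h=\Delta(p)-q^{-1}\sum_{\mu\in\FF_q}\Delta(p+\mu w),\qquad
 \hat g=\hat h+q[p]-\sum_{\mu\in\FF_q}[p+\mu w].
\end{equation}
Let $w$ be null. If $B(p,w)\neq0$, then $\hat h=0$ and $\hat g\in\{-1,n\}$. If $B(p,w)=0$, then $\hat g=\hat h\in\{0,-t/q,nt/q\}$. An element of the first set and an element of the second differ by a unit of $\Lambda$. By the Chinese remainder theorem there is $\pi\in\Lambda[\xi]$ which vanishes on the first set and satisfies $\pi(\xi)=\xi$ on the second. Applying it to $[w]g\in\cC$, we obtain $[w]h\in\cC$.

\step{3} By symmetry $g\in\cC$, and hence $(1-[w])g\in\cC$. Let $w$ be non-null. By (\ref{gh}), $\hat g=n+nt/q$ at $p=0$, and $\hat g=-1-t/q$ at the other multiples of $w$. At the remaining $p$ we have $\hat g=q[p]-\rho$, where $\rho\leq2$ is the number of roots $\mu$ of $Q(p+\mu w)$. Here $\rho\geq1$ if $p$ is null. So
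\[
 \pi(\xi)=\xi(\xi+1)(\xi+2)(\xi-n+1)(\xi+1+t/q)(\xi-n)
\]
vanishes at $\hat g(p)$ for all $p\neq0$. At $\xi=n+nt/q$ the last factor is $nt/q$. The other factors are units of $\Lambda$, since at $t=0$ they become $n,q,q+1,1,q$. Thus $\pi(\hat g)$ is a unit times $\Delta(p)=\hat1$, and $1-[w]\in\cC$.

\step{4} By symmetry $q-A(v)\in\cC$. Its transform equals $nt-n$ at $p=0$, and $1$ or $-n$ elsewhere. The polynomial $\xi(\xi-1)(\xi+n)$ turns it into a unit times $\Delta(p)$. Hence $1\in\cC$.
\end{proof}

\section{Degrees}

\begin{proposition}\label{degree}
For a connected plane graph $\Gamma$, the function $U(\Gamma)$ is an $R$-linear combination of the $U(\Gamma')$ of four-point graphs $\Gamma'$.
\end{proposition}
\begin{proof}
Disconnected graphs are discarded whenever they appear, since they have $U=0$.

\step{1} Consider a vertex of degree $d\geq5$, with consecutive corners $a,b,x,c$. It corresponds to a $d$-gon of the dual graph. Take the amplitudes $\Phi$ of the diagrams that cut this $d$-gon into polygons with fewer than $d$ sides. Call a function \emph{small} if it is a $\Lambda$-linear combination of these $\Phi$, of the products $\Delta(a-b)\Phi$, and of $\Delta(a-b)$. By (I) and (II), a small weight replaces our vertex by vertices of degree less than $d$, and leaves the other degrees unchanged.

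The functions $T$, $N$ and $NT$ are small, as their polygons have $3$, $4$, $d-2$ or $d-1$ sides. So $L$ is small by (\ref{L}), and then $t+qn+qH$ is small by (\ref{N}).

Now convolve (\ref{L}) with $A$ in the variable $c$. This sends $T$ to $qN$. It sends $NT$ to $q$ times the amplitude of the following diagram: an inner vertex $m$ is joined to $a,b,c$, and a second inner vertex is joined to $a,b,m$. Therefore
\[
 A*L=q\,\#\{\mu:\ \mu Q(c-a)+(1-\mu)Q(c-b)=0\}=q(1-H+qT)
\]
is small. Adding $q-qH$ to $t+qn+qH$, we see that $t+q^2$ is small. This is a unit of $\Lambda$, so the constant 1 is small. By induction on the largest degree, and on the number of vertices having it, we reduce to graphs with all degrees at most 4.

\step{2} Attaching a loop multiplies $U$ by the unit $n/q$, so we may assume that all degrees are 3 or 4. The number of trivalent vertices is even. Join two of them by a simple arc that otherwise meets $\Gamma$ only in finitely many transversal crossings with edges. Make the crossings into vertices and the pieces of the arc into new edges. By (II), $Z(\Gamma)$ equals $Z$ of the enlarged graph with the weight $\Delta(p_e)$ on each new edge $e$, where $p_e$ is the value of the flow.

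For null $p$, formula (\ref{AA}) gives
\[
 (A*A*A)(p)=n(q-2)\Delta(p)+\kappa,\qquad\kappa\in\ZZ[q,t].
\]
Up to the factor $q^3$, the weight $A*A*A$ inserts into an edge two 4-valent vertices joined by a triple edge. So each weight $\Delta(p_e)$ is a $\Lambda$-linear combination of this insertion and of the plain edge. All the resulting graphs have two trivalent vertices fewer. Repeating this, we reduce to 4-regular graphs.

\step{3} Subdivide an edge, and join the new vertex by a bridge to another new vertex that carries a loop. This multiplies $U$ by $n/q$ and creates two trivalent vertices. Doing it twice gives a four-point graph.
\end{proof}

\section{Subdivergences}

\begin{proposition}\label{prim}
For a four-point graph $\Gamma$, the function $U(\Gamma)$ is an $R$-linear combination of the $U(\Gamma')$ with $\Gamma'\in\cP$.
\end{proposition}

The idea is to move one trivalent vertex through the graph, leaving behind a thread of new edges that destroys all subdivergences. The proof takes four steps.

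\step{1} We begin with an identity for zigzags. Consider the planar functions of $(a,b,c)$ that vanish unless $a-b$ is null. In this step the factor $[a-b]$ is understood, and $\equiv$ means congruence modulo $t$ times such a planar function. The operator
\[
 (Mf)(a,b,c)=qt^{-1}\sum_m[m-b]\,f(c,m,a)
\]
acts on these functions. Write $I$ for the constant 1, and put
\[
 P=[b-c],\qquad C=\Delta(a-b),\qquad D=\Delta(b-c),\qquad E=\Delta(a-c).
\]
Then $M^jP$ is $q^j$ times the amplitude of the \emph{zigzag} $\Sigma_j$. This diagram is a path $b=b_0,b_1,\dots,b_j$, in which $b_i$ is joined to $a$ for even $i$ and to $c$ for odd $i$, and the last vertex $b_j$ is joined to both.

\begin{lemma}\label{zig}
Each of $P$ and $E$ is congruent to an $R$-linear combination of the $M^jP$ with $j$ odd.
\end{lemma}
\begin{proof}
Put $u=Q(a-c)$. The operator $M$ commutes with multiplication by $[a-c]$ and by $E$, and both multiplications preserve planarity. So we may treat the loci $u\neq0$ and $u=0$ separately. By the definition of $M$ and by (\ref{AA}),
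\[
 MP=qN,\quad MC=qP,\quad MD=q[a-c],\quad MI\equiv I+(q-2)P+\tfrac nqD.
\]

\emph{The locus $u\neq0$.} Here $D=L=T=0$. To find $MH$, apply (\ref{three}) with $r_a=u$ and $r_b=r_c=0$. With $r=Q(b-c)$ and $s=1-\mu_c$, the equation for $\nu$ is
\[
 \mu_b\big((1-s)r+su\big)=s^2u.
\]
It has $q$ solutions if $r=u$, it has $2q-1$ solutions if $r=0$, and it has $q-1$ solutions otherwise. In the last sum of (\ref{three}) only $\lambda_c=0$ contributes, and the sum equals $t-C$. Together with (\ref{N}) this gives
\begin{align*}
 MI&\equiv I+(q-2)P, & q^2MP&\equiv qnI+qH+nC,\\
 MC&=qP, & q^2MH&\equiv-qI+q^2P+qH-C.
\end{align*}
The characteristic polynomial of this $4\times4$ matrix is $\alpha(\xi)/q$, where
\[
 \alpha(\xi)=q\xi^4-(q+1)\xi^3-n^2\xi^2+(2q-1)\xi-1.
\]
So $\alpha(M)P\equiv0$ on this locus.

\emph{The locus $u=0$.} Here $H=T=P$. Put $J=\sum_\mu\Delta(b-\mu a-(1-\mu)c)$. The terms with $\mu\neq0,1$ have the same sum in $J$ as in $L$, so $C+L=E+J$. Also
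\[
 MJ=q\,\#\{\mu:\ \mu Q(b-c)=0\}=q(I+nP).
\]
Thus (\ref{N}) becomes $q^2MP\equiv n(M+1)J+nE$. Applying $M$ to this relation and to the formula for $MI$, we get
\begin{align}
 (qM^2-n^2M-n^2)P&\equiv n(M+1)I+\tfrac nqME,\label{r1}\\
 (M^2-M-n)I&\equiv(q-2)MP.\label{r2}
\end{align}
Define
\[
 \beta(\xi)=q\xi^2-\xi-n^2,\qquad\gamma(\xi)=\xi^2-n\xi-n.
\]
Since $EP=EI=E$, multiplying (\ref{r2}) by $E$ gives $(M^2-M-n)E\equiv(q-2)ME$, that is, $\gamma(M)E\equiv0$. Now apply $M^2-M-n$ to (\ref{r1}), and use (\ref{r2}) and the identity
\[
 (\xi^2-\xi-n)(q\xi^2-n^2\xi-n^2)-n(q-2)\xi(\xi+1)=\beta(\xi)\gamma(\xi).
\]
We find $(\beta\gamma)(M)P\equiv\frac{n(q-2)}qM^2E$ on this locus.

Adding the two loci, and putting $\omega=\alpha\beta\gamma^2$, we obtain
\begin{equation}\label{rec}
 (\alpha\beta\gamma)(M)P\equiv\tfrac{n(q-2)}qM^2\alpha(M)E,\qquad \gamma(M)E\equiv0,\qquad\omega(M)P\equiv0.
\end{equation}

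We claim that for every integer $q\geq3$, the polynomial $\gamma$ is coprime to $\xi\alpha$, and $\omega(\xi)$ is coprime to $\omega(-\xi)$. Note that $\omega(0)\neq0$. Since $\alpha(0)=-1$, the reciprocal of any root of $\alpha$ is an algebraic integer. We check the pairs of factors.
\begin{itemize}
\item The polynomial $\gamma$ is irreducible over $\QQ$, since its discriminant is $(n+2)^2-4$. The reciprocals of its roots have norm $-1/n\notin\ZZ$, so $\gamma(\pm\xi)$ is coprime to $\alpha$. Also $\gamma(-\xi)$ is proportional neither to $\gamma$ nor to $\beta$.
\item A common root of $\beta(\xi)$ and $\beta(-\xi)$ would be 0.
\item A common root of $\alpha(\xi)$ and $\alpha(-\xi)$ would satisfy $\xi^{-2}=(q+1)/(2q-1)$, which is not an integer.
\item For a common root of $\alpha(\xi)$ and $\beta(-\xi)$, the algebraic integer $\eta=1/\xi$ satisfies $n^2\eta^2-\eta=q$. It is rational, since otherwise its trace would be $1/n^2$. So it is an integer, and the equation forces $\eta=1$. But $\alpha(1)=-(q-2)^2\neq0$.
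\end{itemize}
This proves the claim. The two resultants are therefore units of $R$, and both pairs of polynomials are comaximal in $R[\xi]$.

The first pair and (\ref{rec}) show that $E\equiv f(M)P$ for some $f\in R[\xi]$. For any $f\in R[\xi]$, the second pair gives $g\in R[\xi]$ congruent to $f(\xi)$ modulo $\omega(\xi)$ and to $-f(-\xi)$ modulo $\omega(-\xi)$. The odd polynomial $(g(\xi)-g(-\xi))/2$ is then congruent to $f$ modulo $\omega$. Since $\omega(M)P\equiv0$, the lemma follows.
\end{proof}

\step{2} Mark a trivalent vertex $w$ of a four-point graph and call it the \emph{needle}. Let $e$ be an edge that lies on a face at $w$ but is not incident with $w$. A \emph{stitch to $e$} subdivides $e$ by a vertex $z$, draws an edge $wz$ in that face, and makes $z$ the needle. The result is again a four-point graph. (This is the second Henneberg move of rigidity theory.)

We say that a property \emph{can be forced} if $U(\Gamma)$ is an $R$-linear combination of functions $U(\Gamma')$, where each $\Gamma'$ comes from $\Gamma$ by a sequence of stitches having this property.

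\begin{lemma}\label{force}
\textup{(a)} Let $f$ be a face at the needle $w$. Let $e$ be an edge of $f$ not incident with $w$, and let $f'$ be the face on its other side. One can force that all stitches are drawn inside $f$, that the first is to $e$, and, if $f'\neq f$, that the final needle lies on $f'$.

\textup{(b)} For any face $f_0$, one can force that no stitch is drawn in $f_0$ and that the final needle lies on $f_0$.
\end{lemma}
\begin{proof}
First draw $\Sigma_j$ in a pentagon with consecutive corners $a,b,x,c,y$, and put $b_{-1}=x$. The pentagon is cut into quadrilaterals and one triangle. The triangle is $(b_{j-1},b_j,a)$ for odd $j$ and $(b_{j-1},b_j,c)$ for even $j$. It shares a side with the quadrilateral $(a,b_j,c,y)$.

In the dual picture the triangle is a trivalent vertex, which we take as the needle, and this quadrilateral is an adjacent 4-valent vertex $z$. Passing from $\Sigma_j$ to $\Sigma_{j+1}$ subdivides the other edge of $z$ at the corner $b_j$, and joins the new vertex to the needle across the face $b_j$. This is a stitch, provided that $z$ has no loop and is joined to the needle by exactly one edge. The stitch preserves this proviso.

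(a) Subdivide $e$ by a vertex $z$, and merge $z$ with $w$ along an arc in $f$. We get a plane graph $\hat\Gamma$ with a vertex of degree 5. Name its corners $a,b,x,c,y$, so that $a$ and $c$ come from the two sides of the arc and $y$ lies between the two halves of $e$. By (II), $Z(\Gamma)=Z(\hat\Gamma;E)$. By (I) and Lemma \ref{zig}, $U(\Gamma)$ is an $R$-linear combination of the $U(\Gamma_j)$ with $j$ odd, where $\Gamma_j$ arises from $\hat\Gamma$ by inserting $\Sigma_j$.

The graph $\Gamma_1$ comes from $\Gamma$ by two stitches inside $f$. The first goes from $w$ to $e$, and the second goes from $z$ to the edge of $w$ between $a$ and $b$. The proviso holds in $\Gamma_1$. Hence every $\Gamma_j$ with $j\geq1$ comes from $\Gamma$ by stitches inside $f$.

For odd $j$, the triangle and the adjacent quadrilateral form a pentagon
\[
 (a',b',x',c',y')=(y,a,b_{j-1},b_j,c)
\]
with the diagonal $b'c'$. So this pentagon is filled by $\Sigma_0$. By the statement of Lemma \ref{zig} for $P$, we may replace $\Sigma_0$ by odd zigzags. This amounts to further stitches inside $f$. The new triangle has the corner $a'=y$, so the needle lies on $f'$.

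(b) Use induction on the distance in the dual graph from $f_0$ to the nearest face $f$ at the needle. If this distance is positive, take an edge $e$ between $f$ and a face $f'$ that is closer to $f_0$. Since $f'$ is not a face at the needle, $e$ is not incident with the needle. Apply (a). Only $f$ is subdivided, so the distance drops.
\end{proof}

\step{3} For a set $S$ of vertices, let $\epsilon(S)$ be the number of edges with both ends in $S$, and put $\delta(S)=4|S|-2\epsilon(S)$. The \emph{completion} of a four-point graph is the connected 4-regular graph obtained by joining a new vertex $\infty$ to the four trivalent vertices. The even number $\delta(S)$ counts the edges that leave $S$ in the completion. So $\delta(S)\geq2$ for nonempty $S$.

Call $S$ \emph{bad} if $S\neq V(\Gamma)$, $\epsilon(S)\geq1$ and $\delta(S)\leq4$. A four-point graph without bad sets is primitive. Indeed, $|E(\Gamma)|=2|V(\Gamma)|-2$, which means $|E(\Gamma)|=2h_1(\Gamma)$. Each proper connected subgraph $\Gamma'$ with an edge has $|E(\Gamma')|\leq2|V(\Gamma')|-3$, which means $|E(\Gamma')|>2h_1(\Gamma')$.

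\begin{lemma}\label{mono}
If $\Gamma'$ comes from $\Gamma$ by stitches and $S'$ is bad in $\Gamma'$, then $S=S'\cap V(\Gamma)$ is bad in $\Gamma$.
\end{lemma}
\begin{proof}
It suffices to treat one stitch, from $w$ to $e$, with new vertex $z$. Suppose that $z\notin S'$. Then $\epsilon_\Gamma(S)\geq\epsilon_{\Gamma'}(S')$, and $S\neq V(\Gamma)$ because $\delta_{\Gamma'}(V(\Gamma))=6$. So $S$ is bad.

Suppose that $z\in S'$. Then $S$ is a nonempty proper subset of $V(\Gamma)$. If all three edges at $z$ lead to $S$, then $e$ has both ends in $S$. So in every case
\[
 \epsilon_\Gamma(S)\geq\epsilon_{\Gamma'}(S')-2\geq2|S|-2.
\]
Thus $S$ is bad unless it is a single vertex without a loop. In that case at most one edge joins it to $z$, because $e$ is not incident with $w$. This contradicts $\epsilon_{\Gamma'}(S')\geq2$.
\end{proof}

A sequence of stitches subdivides each edge $e$ of $\Gamma$ into a path $\tilde e$. We say that the sequence \emph{visits} $e$ whenever the current needle lies on $\tilde e$. List the edges of $\Gamma$ as $e_1,\dots,e_m$. A \emph{round} is a sequence of stitches that visits $e_1,\dots,e_m,e_1,\dots,e_m$ at weakly increasing times.

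\begin{lemma}\label{round}
If the stitches in Lemma \ref{mono} form a round, then $\delta_{\Gamma'}(S')\geq\delta_\Gamma(S)+2$.
\end{lemma}
\begin{proof}
The edges of the completion of $\Gamma'$ split into trails, one for each edge of the completion of $\Gamma$, with the same ends as that edge. The trail of an edge $e$ of $\Gamma$ is $\tilde e$. The trail of $w\infty$, where $w$ is the initial needle, runs through the successive needles and then to $\infty$. We call it the thread.

Each trail crosses the cut of $S'$ at least as often as its edge crosses the cut of $S$, and with the same parity. If the lemma fails, equality holds for every trail. Then the thread crosses the cut at most once. Moreover $\tilde e$ stays in $S'$ when both ends of $e$ are in $S$, and it avoids $S'$ when neither end is in $S$.

Since $S$ is bad, some edge $e$ has both ends in $S$. Also some edge $e'$ has both ends in the nonempty set $\bar S=V(\Gamma)\setminus S$. Otherwise, if $\bar S$ contained $\tau$ trivalent vertices, we would have
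\[
 \delta_\Gamma(S)=(4|\bar S|-\tau)+(4-\tau)\geq2|\bar S|+4\geq6.
\]
A round visits $e,e',e$ or $e',e,e'$ in this order. So the thread crosses the cut at least twice, a contradiction.
\end{proof}

\step{4} We finish the proof of Proposition \ref{prim}. A visit to a given edge $e$ can be forced at any stage. Indeed, Lemma \ref{force}(b) brings the needle to a face bordering $\tilde e$. If the needle is not yet on $\tilde e$, Lemma \ref{force}(a) forces a stitch to a piece of $\tilde e$. Hence a round can be forced.

Force one round in $\Gamma$, and then another in each resulting graph. By Lemmas \ref{mono} and \ref{round}, a bad set in any of the final graphs would have $\delta\geq2+2+2$. So these graphs have no bad sets.

In each of them choose a face. Take the four trivalent vertices in turn as the needle, and bring them to this face by Lemma \ref{force}(b). The face is never subdivided, and by Lemma \ref{mono} no bad set appears. All the resulting graphs lie in $\cP$.\qed

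\section{Results}

\begin{proof}[Proof of Theorem \ref{main}]
The polynomials $q^j-q$ are units of $R$. By Theorem \ref{bb} and Propositions \ref{planar}, \ref{degree} and \ref{prim}, the function $\#Y(\FF_q)$ is an $R$-linear combination of functions $1-q^{-|E(\Gamma)|}F_\Gamma(q)$ with $\Gamma\in\cP$. It remains to express the constant 1. The wheel with four spokes lies in $\cP$, and its count is $q^7+3q^5-6q^4+4q^3-q^2$ (see \cite{D}, Section 3, for the projective form). This polynomial is a unit of $R$.
\end{proof}

The argument lifts from point counts to classes of varieties.

\begin{theorem}
The classes of the $X_\Gamma$ with $\Gamma\in\cP$ span $K_0(Var_\QQ)\otimes_{\ZZ[\LL]}\QQ(\LL)$ as a vector space over $\QQ(\LL)$.
\end{theorem}
\begin{proof}
We use the Grothendieck rings of varieties with exponentials over a base. Three facts from \cite{CL}, \S1.1, are needed. These rings contain the ordinary Grothendieck rings. An element vanishes if its value at every scheme point of the base vanishes. The sum of $\chi\circ l$ over a vector space vanishes for each nonzero linear form $l$.

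Read Sections 1--4 in these rings, with $q=\LL$, $t=\LL^k$, $W=\AAA^{2k}_\QQ$, and with sums as push-forwards. All our character sums, and Fourier inversion, follow from the third fact by changes of variables. By the second fact, the case distinctions can be made over the residue field of each point.

With one exception, every solution set that we counted explicitly is built from affine spaces over this field by unions and differences, so its class is given by the same formula. The exception is the set of roots in Step 3 of Section 2. Its class $\rho$ is 1 or 2 when there is a rational root, as there is for null $p$. Otherwise $\rho$ is the class of a quadratic extension, and $\rho^2=2\rho$. So $\rho(\rho-1)(\rho-2)=0$ always, and $\pi(\hat g)$ still vanishes for $p\neq0$.

As in Lemma \ref{flow}, $Z(\Gamma)$ is a polynomial in $t$ whose coefficients do not depend on $k$. A polynomial with coefficients in a $\QQ(\LL)$-vector space is zero if it vanishes at infinitely many $t=\LL^k$. So we may again put $t=0$. Finally, every variety over $\QQ$ has a model over $\ZZ$, and the second statement of Theorem \ref{bb} applies. The formula for the wheel holds in the Grothendieck ring \cite{D}.
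\end{proof}

We end with a consequence for individual graphs.

\begin{theorem}
Let $Y$ be a smooth projective variety over $\QQ$, and let $\varrho$ be an irreducible subquotient of the Galois representation $H^i(Y_{\bar\QQ},\QQ_\ell)$ which is not of the form $\QQ_\ell(m)$. For every sufficiently large $h$ there is a planar primitive $\phi^4$ graph $\Gamma$ with $h_1(\Gamma)=h$ such that a Tate twist of $\varrho$ has nonzero multiplicity in $\sum_j(-1)^jH^j_c(X_{\Gamma,\bar\QQ},\QQ_\ell)$. In particular, $F_\Gamma$ is not a polynomial.
\end{theorem}
\begin{proof}
Let $\LL$ act on the Grothendieck group of $\ell$-adic Galois representations by $\otimes\QQ_\ell(-1)$. This group is a free $\ZZ[\LL^{\pm1}]$-module, with one basis element for each irreducible representation up to Tate twist. Write $c(X)\in\ZZ[\LL^{\pm1}]$ for the coefficient of $\varrho$ in the compactly supported Euler characteristic of $X$.

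By the trace formula and the theorems of Chebotarev and Brauer--Nesbitt, a $\QQ(q)$-linear relation between counting functions implies the same relation, with $q=\LL$, between the $c(X)$. In particular $c(X)=0$ when the count of $X$ is a polynomial. By purity, the twists of $\varrho$ occur in the cohomology of $Y$ only in degrees congruent to $i$ modulo 2. So $c(Y)\neq0$, and Theorem \ref{main} gives $\Gamma_0\in\cP$ with $c(X_{\Gamma_0})\neq0$.

The graph $\Gamma_0$ is simple and is not $K_4$, so it has a trivalent vertex adjacent to a 4-valent one. In the dual graph these form a pentagon filled by $\Sigma_0$. Replace $\Sigma_0$ by $\Sigma_j$ to get a plane graph $\Gamma_j$. As in the proof of Lemma \ref{force}, it comes from $\Gamma_0$ by $j$ stitches. It has $h_1(\Gamma_0)+j$ loops, and it is primitive by Lemma \ref{mono}.

By (\ref{rec}), the sequence $q^jU(\Gamma_j)$ satisfies the linear recurrence with characteristic polynomial $\omega$. Hence so does the nonzero sequence $\LL^{j-|E(\Gamma_j)|}c(X_{\Gamma_j})$ in $\QQ(\LL)$. As Puiseux series at $q=\infty$, the roots of $\omega$ have leading terms $\pm q^{1/2}$, $q^{-1}$, $q$ or $-1$. If the ratio of two distinct roots were a root of unity, it would therefore be $-1$. This was excluded in the proof of Lemma \ref{zig}.

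The Skolem--Mahler--Lech theorem \cite{Le} now applies. It implies that in characteristic zero a nonzero recurrent sequence has finitely many zeros, if its characteristic roots are nonzero and no ratio of two distinct ones is a root of unity. Thus $c(X_{\Gamma_j})\neq0$ for all large $j$.
\end{proof}

\end{document}
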